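\documentclass[reqno,12pt]{amsart}
\usepackage[letterpaper,hmargin=1in,vmargin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{\mathbb{R}}
\newcommand\Oh{\mathcal{O}}
\newcommand\D{\partial}
\newcommand\eps{\varepsilon}
\newcommand\one{\mathbf{1}}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\diag{diag}

\newtheorem{lem}{Lemma}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\numberwithin{equation}{section}
\numberwithin{lem}{section}

\title{Spectral uniqueness of spheroids of small eccentricity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an ellipsoid of revolution of small eccentricity in $\R^n$, $n\ge3$, is determined by its Dirichlet eigenvalues among all open subsets of $\R^n$.
\end{abstract}

\maketitle

\section{Introduction}

Which domains in $\R^n$ are determined up to rigid motion by their Dirichlet eigenvalues? Balls are, as noted in Kac's paper \cite{kac}, and some domains are not \cite{ura,gww}. In the plane, Hezari and Zelditch \cite{hz22} proved that ellipses of small eccentricity are determined among all smooth domains. For $n\ge3$ the corresponding question about ellipsoids has been open. In fact, as far as we know, no connected domain other than the ball has been shown to be determined among all smooth domains in any of these dimensions.

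We answer the question for the prolate and oblate spheroids
\[
E=E_\eps=\Big\{(x',x_n)\in\R^{n-1}\times\R:\ |x'|^2+\frac{x_n^2}{1+\eps}<1\Big\}.
\]
Nothing is assumed about the symmetry, topology or regularity of the competitor.

\begin{thm}
For every $n\ge3$ there is $\eps_0>0$ with the following property. Let $|\eps|<\eps_0$, and let $\Omega\subset\R^n$ be an open set whose Dirichlet Laplacian has the same spectrum as that of $E_\eps$, counting multiplicities. Then, after a rigid motion, $\Omega\subset E_\eps$ and $E_\eps\setminus\Omega$ has capacity zero. In particular, if $\Omega$ has Lipschitz boundary, then it is congruent to $E_\eps$.
\end{thm}

Removing a closed set of capacity zero does not change the spectrum, so the conclusion is optimal.

The closest earlier result is \cite{hz22}. Its proof uses the wave trace and the local Birkhoff conjecture of Avila--De Simoi--Kaloshin \cite{adk}, and is specific to the plane. Koval \cite{kov} proves local spectral uniqueness for almost every ellipse. Marvizi--Melrose \cite{mm}, within a restricted class, and Watanabe \cite{wat} obtain other spectrally determined plane domains as solutions of extremal problems. In higher dimensions, Hezari and Zelditch \cite{hz10} determine generic analytic domains with the symmetries of an ellipsoid, among domains of the same kind. Popov and Topalov \cite{pt} study rigidity under deformation for integrable tables in dimension three.

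Our starting point is the method of Datchev and Hezari \cite{dh} (see also \cite{dhv}), who identify a radial potential by showing that two trace invariants force equality in an isoperimetric inequality. Here the two invariants are the first eigenvalue $\lambda_0(\Omega)$ and the volume
\begin{equation}\label{e:vol}
|\Omega|=\lim_{t\to0^+}(4\pi t)^{n/2}\Tr e^{t\Delta_\Omega}.
\end{equation}
Formula \eqref{e:vol} holds for every open set, because $(4\pi t)^{n/2}e^{t\Delta_\Omega}(x,x)$ is at most $1$ and tends to $1$ in $\Omega$. The inequality is that of Faber and Krahn. In the stable form of Brasco--De Philippis--Velichkov \cite{bdv} it says that, if $B$ is the unit ball and $|\Omega|=|B|$, then
\begin{equation}\label{e:fk}
\lambda_0(\Omega)-\lambda_0(B)\ge c_n\inf_{a\in\R^n}|\Omega\,\triangle\,(B+a)|^2 .
\end{equation}

A spheroid is not extremal for this inequality, or even critical. We make it critical by adding small multiples of infinitely many higher eigenvalues. Let $\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of $E$, with real orthonormal eigenfunctions $u_j$. By Hadamard's formula, the shape gradient of $-\lambda_j$ is
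\[
G_j=(\D_\nu u_j)^2|_{\D E}.
\]
A \emph{cluster with gap} $\eta$ is the set $I$ of indices of all eigenvalues in a bounded interval, provided that every other eigenvalue is at distance at least $\eta$ from these. We put $G_I=\sum_{j\in I}G_j$.

\begin{prop}
Let $n\ge3$. There are $C,c>0$ such that for all small $\eps\ne0$ we have
\begin{equation}\label{e:exp}
G_0=\beta_0+\sum_{\ell\ge1}\beta_\ell\, G_{I_\ell},\qquad |\beta_1|\le C|\eps|,\qquad |\beta_\ell|\le C\eps^22^{-\ell}\quad(\ell\ge2).
\end{equation}
Here the $\beta_\ell$ are constants, and $I_\ell$ is a cluster with gap $c|\eps|\ell^{-n}$ whose eigenvalues are at most $C\ell^2$. The cluster $I_1$ consists of a single index in $\{1,\dots,n\}$, whose eigenfunction is radial in $x'$ and odd in $x_n$.
\end{prop}

In \S\ref{s:proof} we deduce the theorem. The point is that the added eigenvalues cancel the first variation at $E$, while their second variation is too small to affect the coercivity behind \eqref{e:fk}. In \S\ref{s:exp} we prove the proposition by continuing spheroidal wave functions to the complex domain. Eigenvalues of $E_\eps$ cross as $\eps$ varies, so we cannot isolate individual ones. We use instead states which, in the complex domain, dominate all others of nearly the same energy. This is why no values of $\eps$ have to be excluded.

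The argument does not treat Neumann conditions, large eccentricity, or ellipsoids without an axis of revolution. It also does not apply when $n=2$, where the gaps we need are absent.

\section{Proof of the theorem}\label{s:proof}

Suppose that there is a sequence $\eps\to0$, and for each term an open set $\Omega$ isospectral to $E=E_\eps$, for which the conclusion fails. We omit the index of the sequence and pass to subsequences freely. The constants $C,c,N$ depend only on $n$ and may change from line to line.

By \eqref{e:vol} we have $|\Omega|=|E|$. By \eqref{e:fk} and scaling, we may translate $\Omega$ so that $|\Omega\triangle B|\to0$. Let $u\ge0$ and $u_B\ge0$ be the normalized first eigenfunctions of $\Omega$ and $B$, extended by zero, and let $\lambda_B=\lambda_0(B)$. Sobolev's inequality gives $\int_{\R^n\setminus B}u^2\to0$. So every weak $H^1$ limit of $u$ lies in $H^1_0(B)$, has $L^2$ norm one, and has energy at most $\lambda_B$. Hence $u\to u_B$ in $H^1(\R^n)$.

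Let $\Xi(x)=\chi(|x|)x$, where $\chi\in C_0^\infty(\R)$ equals $1$ on $[0,2]$. The map $a\mapsto a+\int\Xi(x-a)u^2dx$ tends to zero uniformly on $|a|\le1/2$, so by Brouwer's theorem it has a fixed point, which tends to zero. After a further translation we may therefore assume that
\begin{equation}\label{e:center}
\int\Xi\,u^2\,dx=0.
\end{equation}
We are still free to rotate $\Omega$ about the origin.

Next we extend the eigenfunctions of $E$. Write $E=TB$ with $T=\diag(1,\dots,1,\sqrt{1+\eps})$, and put
\[
\rho(x)=|T^{-1}x|,\qquad d=\min(|\rho-1|,1).
\]
Extend each $G_j$ to be homogeneous of degree zero. On $\D B$ we have $\D_r^2u_B=-(n-1)\D_ru_B$, and we set $g=(\D_ru_B)^2|_{\D B}$. Thus $u_B|_B$ has a smooth radial extension $b_B$ which is constant outside $2B$ and satisfies $b_B<0$ and $|\nabla b_B|^2\le g-c\min(|x|-1,1)$ for $|x|>1$. Fix a linear extension operator $\mathcal E\colon C^\infty(\overline B)\to C_0^\infty(2B)$ which commutes with $O(n)$ and is bounded in each $C^k$. Define $b$ and $U_j$ by
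\[
b\circ T=b_B+\mathcal E(u_0\circ T-u_B),\qquad U_j\circ T=\mathcal E\big((u_j/u_0)\circ T\big).
\]
By elliptic regularity, $b\circ T\to b_B$ in $C^\infty$ and $\|U_j\|_{C^3}\le C\lambda_j^N$. Consequently
\begin{equation}\label{e:b}
\begin{gathered}
b\le0\quad\text{and}\quad G_0-|\nabla b|^2\ge cd\quad\text{outside }E,\\
G_0-|\nabla b|^2=\big(2(n-1)g+\Oh(d)+o(1)\big)(\rho-1)\quad\text{near }\D E .
\end{gathered}
\end{equation}
Moreover $(\Delta+\lambda_0)b$ and $(\Delta+\lambda_j)(bU_j)$ vanish in $E$, and outside $E$ they are $\Oh(d)$ and $\Oh(\lambda_j^Nd)$ respectively.

We measure the distance from $\Omega$ to $E$ by
\[
D=\int_\Omega(|\nabla z|^2+z^2)\,dx+\int|f|\,d\,dx,\qquad\text{where } z=u-b,\quad f=\one_\Omega-\one_E .
\]
Then $D\to0$, uniformly over rotations of $\Omega$. Also $D\ne0$. Indeed, if $D=0$, then $|\Omega\triangle E|=0$, so $\Omega\subset E$, and $u_0=u\in H^1_0(\Omega)$. Since $u_0>0$ in $E$, this means that $E\setminus\Omega$ has capacity zero, contrary to assumption. Splitting according to whether $d<\sqrt D$ shows that $\int|f|\le C\sqrt D$. Note also that $0\le u\le z$ outside $E$.

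The first lemma says that the first variation of a cluster is quadratically small. For the ball, estimates of this type for sums over a multiple eigenvalue are proved in \cite{blnp} by a different method.

\begin{lem}\label{l:cluster}
If $I$ is a cluster with gap $\eta\le1$ whose eigenvalues are at most $M$, then
\[
\Big|\int fG_I\,dx\Big|\le CM^ND/\eta .
\]
\end{lem}

\begin{proof}
Let $H=-\Delta_\Omega$. As in \cite{ppw}, we use multiples of the ground state as trial functions. The function $\phi_j=uU_j$ lies in the domain of $H$, and $(H-\lambda_j)\phi_j=\mathcal L_ju$, where
\[
\mathcal L_jv=(\lambda_0-\lambda_j)U_jv-2\nabla U_j\cdot\nabla v-v\Delta U_j .
\]
We have $\mathcal L_jb=U_j(\Delta+\lambda_0)b-(\Delta+\lambda_j)(bU_j)$. Writing $u=b+z$, we obtain for $\lambda_i,\lambda_j\le M$
\begin{equation}\label{e:quasi}
\|(H-\lambda_j)\phi_j\|_{L^2(\Omega)}+|\langle\phi_i,\phi_j\rangle-\delta_{ij}|\le CM^N\sqrt D .
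\end{equation}
Let $\mathfrak q(v,w)=\int_\Omega(\nabla v\cdot\nabla w-\lambda_jvw)$. Since $zU_j=\phi_j-bU_j$,
\[
\mathfrak q(\phi_j,\phi_j)=\mathfrak q(zU_j,zU_j)-2\int\phi_j(\Delta+\lambda_j)(bU_j)-\mathfrak q(bU_j,bU_j).
\]
The first two terms on the right are $\Oh(M^ND)$. The integrand of the last one equals $G_j+\Oh(M^Nd)$, and its integral over $E$ is zero. Thus
\begin{equation}\label{e:had}
\langle(H-\lambda_j)\phi_j,\phi_j\rangle=-\int fG_j\,dx+\Oh(M^ND).
\end{equation}

The cluster has at most $CM^{n/2}$ elements, so $|\int fG_I|\le CM^N\sqrt D$. This proves the lemma unless $\sqrt D/\eta\le cM^{-N'}$, where we may take $c$ as small and $N'$ as large as we wish. In that case let $\Pi$ be the spectral projection of $H$ for the eigenvalues $\lambda_j$, $j\in I$. By isospectrality, $\Pi$ has rank $|I|$, $\Tr H\Pi=\sum_I\lambda_j$, and $\|(1-\Pi)\phi_j\|\le CM^N\sqrt D/\eta$ for $j\in I$. By \eqref{e:quasi} the $\Pi\phi_j$ form a basis of the range of $\Pi$, and the dual basis satisfies $\|\psi_j-\phi_j\|\le CM^N\sqrt D/\eta$. Computing the trace in this basis gives
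\[
\sum_{j\in I}\langle(H-\lambda_j)\phi_j,\psi_j\rangle=0 .
\]
Now replace $\psi_j$ by $\phi_j$ and apply \eqref{e:quasi} and \eqref{e:had}.
\end{proof}

For $I_1=\{j\}$ we remove the factor $1/\eta$ by choosing the rotation. Let $\Pi$ now be the spectral projection of $H$ for $\lambda_1,\dots,\lambda_n$. These eigenvalues are at distance at least $c$ from the others. For $e\in S^{n-1}$, let $U^e$ be $U_j$ rotated so that its axis is $e$. This is well defined, continuous in $e$, and odd in $e$. By \eqref{e:quasi}, applied to the rotations of $\Omega$, we have $\|\Pi(uU^e)\|\to1$ uniformly in $e$. So $e\mapsto\Pi(uU^e)/\|\Pi(uU^e)\|$ is an odd map between spheres of dimension $n-1$, and by Borsuk's theorem it is onto. We may therefore rotate $\Omega$ so that $(H-\lambda_j)\Pi\phi_j=0$. Then
\[
\langle(H-\lambda_j)\phi_j,\phi_j\rangle=\langle(H-\lambda_j)\phi_j,(1-\Pi)\phi_j\rangle=\Oh(D),
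\]
and \eqref{e:had} gives $\int fG_{I_1}=\Oh(D)$.

We integrate \eqref{e:exp} against $f$. Since $\int f=0$, we find
\begin{equation}\label{e:small}
\Big|\int fG_0\,dx\Big|\le C|\eps|D+C\sum_{\ell\ge2}\eps^22^{-\ell}\ell^N\frac D{|\eps|}\le C|\eps|D .
\end{equation}
(If $\eps=0$, then $G_0$ is constant and \eqref{e:small} is trivial.) The next lemma contradicts \eqref{e:small}, and so completes the proof of the theorem. It is a form of Faber--Krahn stability centered at $E$; compare \cite{bdv,akn} for the ball.

\begin{lem}
Along a subsequence, $\liminf D^{-1}\int fG_0\,dx>0$.
\end{lem}

\begin{proof}
We expand $\int_\Omega(|\nabla z|^2-\lambda_0z^2)$ and use that $\Omega$ and $E$ have the same first eigenvalue. This gives
\begin{equation}\label{e:id}
\begin{gathered}
\int fG_0=\int_\Omega|\nabla z|^2+\int f(G_0-|\nabla b|^2)-J,\\
J=\lambda_0\int_\Omega z^2-\lambda_0\int fb^2+2\int u(\Delta+\lambda_0)b .
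\end{gathered}
\end{equation}
Fix a small $\delta>0$. We consider three regions in turn.

Let $K=\{\rho<1-\delta\}$. Almost everywhere on $K\setminus\Omega$ we have $\nabla z=-\nabla b$ and $|z|=b\ge c\delta$. By Sobolev's inequality,
\[
|K\setminus\Omega|^{1-2/n}\le C_\delta\|z\|^2_{H^1(K)}\le C_\delta(D+|K\setminus\Omega|).
\]
Since $|K\setminus\Omega|\to0$, it follows that $|K\setminus\Omega|=o(D)$. This holds for every $\delta$, so along a subsequence $D^{-1/2}z\circ T$ converges weakly in $H^1_{\rm loc}(B)$ to some $\zeta$ with $\|\zeta\|_{H^1(B)}\le1$. The convergence is strong in $L^2_{\rm loc}(B)$, and in $L^2$ of each sphere of radius less than one.

Next, $|\Omega\cap\{\rho>1+\delta/4\}|\le4D/\delta$, so the squared $H^1$ norm of $u$ on $\{\rho>1+\delta/4\}$ is at most $C_\delta D$. Cutting off and applying the inequalities of H\"older and Sobolev, we get
\begin{equation}\label{e:outer}
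\int_{\rho>1+\delta/2}u^2=o(D).
\end{equation}

In the shell $\Sigma=\{|\rho-1|<\delta\}$ we work on the rays $t\mapsto tT\omega$, $\omega\in S^{n-1}$, along which $b$ decreases. Put $t_0=1-\delta$. On almost every ray, at points of $\Omega\cap\Sigma$,
\[
|z(t)|\le|z(t_0)|+\int_{t_0}^{1+\delta}\one_\Omega|\D_tz|+C\int_{t_0}^1|f|+C(t-1)_+ .
\]
We have $(\int_{t_0}^1|f|)^2\le2\int_{t_0}^1|f|d$. Squaring and integrating therefore gives
\begin{equation}\label{e:shell}
\limsup D^{-1}\int_{\Omega\cap\Sigma}z^2\le C\delta .
\end{equation}
By \eqref{e:outer} there is $t_1\in(1+\delta/2,1+\delta)$ with $\int u(t_1T\omega)^2d\omega=o(D)$. On almost every ray,
\[
z(t_0)=u(t_1)+\int_{t_0}^{t_1}f|\D_tb|-\int_{t_0}^{t_1}\one_\Omega\,\D_tz .
\]
Using $b$ as the variable of integration on each side of $t=1$, where $f$ has opposite signs, we see that
\[
\Big(\int_{t_0}^{t_1}f|\D_tb|\Big)^2\le2\int_{t_0}^{t_1}|f|\,|b|\,|\D_tb|\le(2g+C\delta+o(1))\int_{t_0}^{t_1}|f|d .
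\]
Hence
\begin{equation}\label{e:trace}
\|\zeta(t_0\,\cdot)\|_{L^2(S^{n-1})}\le\Big((2g+C\delta)\liminf D^{-1}\int_\Sigma|f|d\Big)^{1/2}+C\sqrt\delta .
\end{equation}

We now pass to the limit in \eqref{e:id}. On $\{\rho>1+\delta\}$ the integrand of $J$ is $\lambda_0u^2+2u\Delta b$, which contributes $o(D)$ by \eqref{e:outer} and the Cauchy--Schwarz inequality. The shell contributes $\Oh(\delta D)$ by \eqref{e:shell}. Since $\delta$ is arbitrary, $J/D\to\lambda_B\int_B\zeta^2$. By \eqref{e:b} and \eqref{e:trace}, letting $\delta\to0$,
\[
\liminf D^{-1}\int fG_0\ \ge\ Q(\zeta):=\int_B(|\nabla\zeta|^2-\lambda_B\zeta^2)+(n-1)\int_{\D B}\zeta^2 .
\]

If $\zeta=0$, the same estimates give
\[
\int fG_0\ge\int_\Omega|\nabla z|^2+c\int|f|d-o(D),\qquad \int_\Omega z^2\le(C\delta+o(1))D+C_\delta\int|f|d ,
\]
and the lemma follows from the definition of $D$. It remains to show that $Q(\ze```

The line above was cut off mid-sentence; the source continues from that sentence.

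```latex
and the lemma follows from the definition of $D$. It remains to show that $Q(\zeta)>0$ if $\zeta\ne0$.

For $\psi\in C_0^\infty(B)$, we test the equations for $u$ and $b$ against $\psi u/b=\psi+\psi z/b$ and subtract. This gives $\int(\nabla z\cdot\nabla\psi-\lambda_0z\psi)=\Oh(D)$, so $(\Delta+\lambda_B)\zeta=0$ in $B$. Thus the spherical harmonic components of $\zeta$ of degrees $0$ and $1$ have the form $a_0u_B$ and $a\cdot\nabla u_B$. If $\Theta$ is $1$ or a component of $\Xi$, then $\int\Theta u^2=\int_E\Theta b^2$ by normalization and \eqref{e:center}, and so $\int_\Omega\Theta bz=\Oh(D)$. Hence $\zeta$ is orthogonal to $u_B$ and to each $x_iu_B$, which forces $a_0=0$ and $a=0$.

The form $Q$ is nonnegative on functions of degree one. Indeed, $\D_iu_B$ solves the equation, satisfies the Robin condition $(\D_r+n-1)\D_iu_B=0$ on $\D B$, and has a radial factor of one sign, so it is the ground state of $Q$ in that sector. In higher degrees the angular part of $Q$ is strictly larger. Therefore $Q(\zeta)>0$.
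\end{proof}

\section{The expansion of the shape gradient}\label{s:exp}

This section proves the proposition. We write $\asymp$ for comparability with constants depending only on $n$.

We begin with the classical separation of variables (see \cite{ms} for $n=3$). Write
\[
x=(\sqrt s\,\omega',\sqrt{s+\eps}\,\omega_n),\qquad\omega\in S^{n-1},\qquad s>s_-=\max(0,-\eps),
\]
and put $\omega_n=\sin\varphi$ and $y=\cos^2\varphi$. Then $\D E=\{s=1\}$. The spherical harmonics of degree $m$ in $\omega'/|\omega'|$ form a space of dimension $h_m\asymp(1+m)^{n-3}$, with eigenvalue $\mu=m(m+n-3)$. On this sector
\[
(s+\eps y)\Delta=w^{-1}\D_s\,p\,\D_s-\frac{\eps\mu}s+\Delta_{S^{n-1}},\qquad w=\frac{s^{(n-3)/2}}{\sqrt{s+\eps}},\quad p=4s(s+\eps)w .
\]
So $X(s)Y(\omega)$ is a Dirichlet eigenfunction with eigenvalue $\lambda$ if
\begin{equation}\label{e:sep}
(-\Delta_{S^{n-1}}-\eps\lambda y)Y=AY,\qquad (pX')'=w\Big(A-\lambda s+\frac{\eps\mu}s\Big)X,\qquad X(1)=0,
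\end{equation}
and $X$ is regular at $s_-$. For $\eps>0$, regular means bounded. For $\eps<0$, it means smooth in $\sqrt{s+\eps}$, with the parity that $Y$ has in $\omega_n$. (The remaining singular set of the coordinates has codimension at least two, so it is removable for bounded solutions.) Expanding an arbitrary eigenfunction in the $Y$'s shows that these products span each eigenspace. Products with the same $\lambda$ and different $A$ are orthogonal, either by symmetry or because both factors are.

In the sector $m$, denote the eigenvalues of $-\Delta_{S^{n-1}}-\gamma y$ by $A_{\ell,m}(\gamma)$, $\ell=m,m+1,\dots$. They are $1$-Lipschitz in $\gamma$ and equal $\ell(\ell+n-2)$ at $\gamma=0$. For fixed $\lambda$, $m$ and parity, the values of $A$ admitted by the radial problem form a sequence $\Lambda_1>\Lambda_2>\cdots$. A \emph{state} with labels $(\ell,m,r)$ is a solution $\lambda$ of $A_{\ell,m}(\eps\lambda)=\Lambda_r$, together with its $h_m$ eigenfunctions. It is \emph{principal} if $r=1$, and then we take $X>0$.

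Every state satisfies
\begin{equation}\label{e:crude}
\mu\le\lambda,\qquad \mu-|\eps|\lambda\le A\le\lambda+|\eps|\mu .
\end{equation}
The first bound holds because $|x'|<1$ in $E$, and the last because $A\le\sup_{s_-<s<1}(\lambda s-\eps\mu/s)$. A principal state exists for every $\ell\ge m$, and it has $\lambda\le C(1+\ell)^2$. Indeed, $\Lambda_1<\mu\le A_{\ell,m}(0)$ at $\lambda=0$, while a fixed test function gives $\Lambda_1\ge\lambda/2-C(1+\mu)$.

If $\lambda\to\infty$, $\eps\to0$ and $\mu=o(\lambda)$, then
\begin{equation}\label{e:airy}
\Lambda_r=\lambda-\eps\mu-(\sigma_r+o(1))\lambda^{2/3},\qquad r=1,2,
\end{equation}
where $\sigma_1<\sigma_2$ are the first Dirichlet eigenvalues of $-4\D_t^2+t$ on $(0,\infty)$. To see this, use Dirichlet--Neumann bracketing at $s=1-\theta$. To the left of this point, $\lambda s-\eps\mu/s\le(1-\theta)\lambda+\mu$. To the right, $\lambda s-\eps\mu/s=\lambda-\eps\mu-(1+o(1))\lambda(1-s)$, and $w$ and $p/4$ are $1+\Oh(\theta)+o(1)$. Substitute $t=\lambda^{1/3}(1-s)$, pass to the limit, and let $\theta\to0$.

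Put $\alpha=(n-2)/2$, and write the factor of $Y$ depending on $\varphi$ as $W(\varphi)\cos^{-\alpha}\varphi$, with $W$ real and $\int_{-\pi/2}^{\pi/2}W^2=1$. Then
\begin{equation}\label{e:W}
W''+\Big(A+\alpha^2+\eps\lambda\cos^2\varphi-\frac{\mu+\alpha(\alpha-1)}{\cos^2\varphi}\Big)W=0 .
\end{equation}
This factor is $\cos^m\varphi$ times an even or odd entire function of $\sin\varphi$. Hence
\[
F(y)=h_mW(\varphi)^2\cos^{-2\alpha}\varphi
\]
is entire in $y$. On $\D E$ we have $|\nabla s|^2=4(1+\eps)/(1+\eps y)$. So, summing over the eigenfunctions of the state,
\begin{equation}\label{e:GF}
(1+\eps y)\sum_jG_j=\varkappa F(y),\qquad\varkappa\asymp\lambda .
\end{equation}
The size of the constant $\varkappa$ comes from Rellich's identity $\int_{\D E}G_j\,x\cdot\nu=2\lambda$.

For bounded $\ell$, ordinary perturbation theory suffices. The function $F$ depends analytically on $\eps\lambda$, locally uniformly in $y$. At $\eps=0$ it is a polynomial of degree $\ell$ with all zeros in $[0,1]$. In the basis of spherical harmonics of degrees $L\ge m$ in the sector $m$, multiplication by $\omega_n$ is the Jacobi matrix with zero diagonal and $(L,L+1)$ entry $a_L$, where
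\begin{equation}\label{e:aL}
a_L^2=\frac{(L+1)(L+n-2)-\mu}{(2L+n)(2L+n-2)} .
\end{equation}
By Siegel's theorem, $J_\nu$ and $J_{\nu+k}$ have no common positive zero for rational $\nu\ge0$ and integer $k\ge1$ \cite[\S15.28]{watson}. So each eigenvalue $\lambda$ of the ball belongs to a single degree $\ell$. For $\ell\ge1$, Hadamard's formula shows that it splits into the branches $\lambda-\eps\lambda(a_{\ell-1}^2+a_\ell^2)+\Oh(\eps^2)$, $0\le m\le\ell$. These have distinct slopes. Therefore
\begin{equation}\label{e:bounded}
\text{for bounded $\ell$ and small $\eps$, each principal state is a cluster with gap $c_\ell|\eps|$.}
\end{equation}

The next lemma is the substitute for large $\ell$.

\begin{lem}\label{l:diff}
Let $\ell\to\infty$ and $\eps\to0$. Consider two principal states, with labels $(\ell,m,1)$ and $(\tilde\ell,\tilde m,1)$, where $\tilde\ell/\ell\to1$ and $m,\tilde m=\Oh(\ell^{3/4})$. Then $\lambda$ and $A$ are $(1+o(1))\ell^2$, we have $\int W^2\cos^2\varphi\,d\varphi\to1/2$, and
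\begin{align}
\tilde A-A&=(1+o(1))(\tilde\lambda-\lambda)-(1+o(1))\eps(\tilde\mu-\mu)+\Oh(\eps^2),\label{e:rad}\\
\tilde A-A&=(2+o(1))\ell(\tilde\ell-\ell)-(\tfrac12+o(1))\eps(\tilde\mu-\mu)+\Oh(|\eps|\,|\tilde\lambda-\lambda|).\label{e:ang}
\end{align}
If the states are distinct and $\tilde\ell=\ell$, then eventually $|\tilde\lambda-\lambda|\ge|\eps|/3$.
\end{lem}

\begin{proof}
The first assertion follows from \eqref{e:crude}, \eqref{e:airy} and $|A-\ell(\ell+n-2)|\le|\eps|\lambda$.

To prove \eqref{e:rad}, fix a small $\theta>0$. On $(s_-,1-\theta]$ we eventually have $A-\lambda s+\eps\mu/s\ge\theta\lambda/2$, so $X$ and $pX'$ are nonnegative and increasing there. For $s\ge s_0=2|\eps|$ we have $p\asymp s^{n/2}$ and $w\asymp s^{n/2-2}$. Integrating the equation twice gives
\[
X((1+\theta)s)\ge c_\theta\lambda X(s)\qquad\text{if }s\ge s_0\text{ and }(1+\theta)s\le1-\theta .
\]
The same holds for $\tilde X$. Since $\theta$ is arbitrary, the averages of $s$ and $1/s$ with respect to $wX\tilde X\,ds$ on $[s_0,1]$ tend to $1$. Iterating the inequality also gives
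\[
X(s_0)+s_0X'(s_0)\le CX(2s_0)\le C|\eps|X(1/2).
\]
So $p(\tilde X'X-X'\tilde X)$ at $s_0$ is $\Oh(\eps^2)$ times the total mass of this measure. Green's formula on $[s_0,1]$ now yields \eqref{e:rad}. If $(\tilde\ell,\tilde m)=(\ell,m)$, we can integrate from $s_-$ instead, with no boundary term. In that case \eqref{e:rad} holds without the term $\Oh(\eps^2)$.

To prove \eqref{e:ang}, put $\gamma=\eps\lambda=o(\ell^2)$. By the Lipschitz bound in $\gamma$, it suffices to show that
\begin{equation}\label{e:two}
\begin{aligned}
A_{\ell,\tilde m}(\gamma)-A_{\ell,m}(\gamma)&=-(\tfrac12+o(1))\gamma\ell^{-2}(\tilde\mu-\mu),\\
A_{\ell+1,m}(\gamma)-A_{\ell,m}(\gamma)&=(2+o(1))\ell ,
\end{aligned}
\end{equation}
for every $\gamma=o(\ell^2)$. We use matrices indexed by $L\ge0$. Let $\mathsf D=\diag(L(L+n-2))$, and let $\mathsf T_m$ be the matrix of $\omega_n^2$ in the sector $m$, extended by zero to $L<m$. Then $A_{\ell,m}(\gamma)+\gamma$ is eigenvalue number $\ell$, counting from zero, of $\mathsf H_m=\mathsf D+\gamma\mathsf T_m$.

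The nonzero entries of $\mathsf T_m$ are $a_{L-1}^2+a_L^2$ at $(L,L)$, and $a_La_{L+1}$ at $(L,L+2)$ and $(L+2,L)$. For $L\ge\ell/3$, formula \eqref{e:aL} shows that they equal $\frac12+o(1)$ and $\frac14+o(1)$, and that they change by $\Oh(1/\ell)$ when $L$ increases by one. It also shows that their derivatives in $\mu$ are $-(\frac12+o(1))L^{-2}$ and $-(\frac14+o(1))L^{-2}$.

Let $\mathsf H$ be a convex combination of $\mathsf H_m$ and $\mathsf H_{\tilde m}$, and let $v$ be a real unit eigenvector for its eigenvalue number $\ell$. Since $\gamma=o(\ell^2)$, we have $\sum(L^2/\ell^2-1)^2v_L^2=o(1)$. For $L\le3\ell/4$ the eigenvalue equation gives $|v_L|\le\frac14(|v_{L-2}|+|v_{L+2}|)$, and hence $|v_L|\le e^{-c\ell}$ for $L\le\ell/2$. Let $(\mathsf Sv)_L=v_{L+2}$. The identity $\langle[\mathsf H,\mathsf S]v,v\rangle=0$ reads $\sum(4L+\Oh(1))v_Lv_{L+2}=\Oh(|\gamma|/\ell)$, so $\sum v_Lv_{L+2}=o(1)$. Consequently
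\[
\langle\mathsf T_mv,v\rangle=\tfrac12+o(1),\qquad\langle(\mathsf T_{\tilde m}-\mathsf T_m)v,v\rangle=-(\tfrac12+o(1))\ell^{-2}(\tilde\mu-\mu).
\]
In the second formula, the exponentially small terms are absorbed because $|\tilde\mu-\mu|\ge1$ when $\tilde m\ne m$. The first formula proves the assertion about $W$. Integrating the second along the segment from $\mathsf H_m$ to $\mathsf H_{\tilde m}$ proves the first line of \eqref{e:two}.

For the second line, let $\mathsf H'=0\oplus\mathsf H_m$ be $\mathsf H_m$ with both indices raised by one. Its eigenvalue number $\ell+1$ is eigenvalue number $\ell$ of $\mathsf H_m$. For $L\ge\ell/2$, the matrix $\mathsf H_m-\mathsf H'$ is $\diag(2L+\Oh(1))$ plus a band matrix with entries $o(\ell)$. Along the segment from $\mathsf H'$ to $\mathsf H_m$ the eigenvectors are localized as above. So eigenvalue number $\ell+1$ has derivative $(2+o(1))\ell$ along it, as required.

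Finally, let $\tilde\ell=\ell$ and subtract \eqref{e:ang} from \eqref{e:rad}. If $\tilde m\ne m$, we get $\tilde\lambda-\lambda=(\frac12+o(1))\eps(\tilde\mu-\mu)$. If $\tilde m=m$, we get $\tilde\lambda=\lambda$, and the states coincide.
\end{proof}

For each $\ell\ge1$ we now select a principal state with labels $(\ell,\lfloor\sqrt{\ell-1}\rfloor,1)$, and denote its function $F$ by $F_\ell$. For this state $\mu=\Oh(\ell)$ and $h_m\asymp\ell^{(n-3)/2}$.

\begin{lem}\label{l:growth}
There are $K,R_0\ge2$, depending only on $n$, such that for every fixed $R>R_0$ the following hold on the annulus $R_0\le|y|\le R$.
\begin{enumerate}
\item For all sufficiently small $\eps$ and all $\ell\ge1$, we have $K^{-1}\le|F_{\ell+1}/(yF_\ell)|\le K$.
\item As $\ell\to\infty$ and $\eps\to0$, we have $\sum|\tilde F|=o(|F_\ell|)$ uniformly. The sum is over all other states whose eigenvalue is within $|\eps|/10$ of that of the $\ell$th selected state.
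\end{enumerate}
\end{lem}

\begin{proof}
We use the Liouville--Green method \cite[Chapter 6]{olver}. Write $R_0=\cosh^2\tau_0$ and $R=\sinh^2\tau_1$, where $\tau_0\ge4$ is chosen below. Each point of the annulus is $\cos^2\varphi$ with $|\re\varphi|\le\pi/2$ and $\tau=\im\varphi\in[\tau_0,\tau_1]$. We reach $\varphi$ by the unit speed path made of the segments from $0$ to $i(\tau-2)$ and from there to $\varphi$. We take $\eps$ small in terms of $R$, and then all constants below are independent of $R$.

With $A$ and $\lambda$ those of the $\ell$th selected state, put
\[
q=q_\ell=(A+\alpha^2+\eps\lambda\cos^2\varphi)^{1/2},\qquad\Phi_\ell(\varphi)=\im\int_0^\varphi q .
\]
By Lemma~\ref{l:diff} there is $\ell_1=\ell_1(n)$ such that for $\ell\ge\ell_1$ we have, along the path,
\[
\ell/2\le|q|\le2\ell,\qquad\im(q\dot\varphi)\ge\ell/4,\qquad|q'/q|\le C|\eps|R .
\]
Write equation \eqref{e:W}, for an arbitrary state, as $W''+(q^2+V)W=0$. The functions $W_\pm=q^{1/2}W\pm iq^{-1/2}W'$ satisfy
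\begin{equation}\label{e:sys}
W_\pm'=\mp iqW_\pm+\frac{q'}{2q}W_\mp\mp\frac{iV}{2q}(W_++W_-).
\end{equation}
Let $P=|W_+|^2+|W_-|^2=2|q||W|^2+2|W'|^2/|q|$. Along any unit speed path,
\begin{equation}\label{e:gron}
|\dot P/P|\le2|\im(q\dot\varphi)|+C(|V|+|q'|)/|q| .
\end{equation}
On the imaginary axis $q$ and $V$ are real, and \eqref{e:sys} gives the sharper bound
\begin{equation}\label{e:gron2}
|\dot P/P|\le|2q+V/q|+|q'/q| .
\end{equation}

Consider first the selected state itself. Here $V=\Oh(\ell|\cos\varphi|^{-2})$, so $(|V|+|q'|)/|q|$ is bounded and has bounded integral along the path. After increasing $\ell_1$, Lemma~\ref{l:diff} gives $\int W^2\cos^2\varphi\ge1/3$, and so $\int_{|\varphi|\le\pi/3}W^2\ge1/12$. On this real interval $P\asymp P(0)$ by \eqref{e:gron}, and $\int(W')^2\le C\ell^2$ by the interior estimate for \eqref{e:W}. Thus $P(0)\asymp\ell$.

The ratio $\varrho=|W_-/W_+|$ equals $1$ at $0$, and along the path it satisfies $\dot\varrho\le-\ell\varrho/2+C(1+\varrho)^2$. After increasing $\ell_1$ again, it follows that $\varrho\le1$ throughout and $\varrho\le1/2$ at the endpoint. The equation for $W_+$ then gives
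\begin{equation}\label{e:size}
|W(\varphi)|\asymp e^{\Phi_\ell(\varphi)} .
\end{equation}
By \eqref{e:rad} and \eqref{e:ang}, both $A$ and $\lambda$ increase by $(2+o(1))\ell$ from one selected state to the next. For bounded $\ell$ we have $q_\ell\to\ell+\alpha$ as $\eps\to0$. Hence $q_{\ell+1}-q_\ell\to1$ as $\eps\to0$, uniformly along the paths and in $\ell\ge\ell_1$. So \eqref{e:size} gives $|F_{\ell+1}/F_\ell|\asymp e^{2\tau}\asymp|y|$, which is (1) for $\ell\ge\ell_1$. For $\ell<\ell_1$, (1) follows from the convergence of $F_\ell$ to a polynomial of degree $\ell$ with zeros in $[0,1]$.

For (2), mark the data of another state by tildes, and put $\xi=(\tilde\mu+|\tilde A-A|)/\ell$. There are three cases.
\begin{enumerate}
\item[(a)] $\tilde m>\ell^{3/4}$. By \eqref{e:crude} and \eqref{e:airy}, $\tilde A-A\le|\eps|\tilde\mu+C\ell^{4/3}$. Also $\xi\ge\ell^{1/2}$.
\item[(b)] $\tilde m\le\ell^{3/4}$ and $\tilde r\ge2$. By \eqref{e:airy}, $\tilde A-A\le|\eps|\tilde\mu-c\ell^{4/3}$, so $\xi\ge c\ell^{1/3}$.
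\item[(c)] $\tilde m\le\ell^{3/4}$ and $\tilde r=1$. Then $\tilde\ell/\ell\to1$ by \eqref{e:airy}. By Lemma~\ref{l:diff}, $\tilde\ell\ne\ell$, and each $\tilde\ell$ occurs at most once. By \eqref{e:rad}, $|\tilde A-A|\le C|\eps|(\tilde\mu+\ell)$, and then \eqref{e:ang} gives $\xi\ge c|\tilde\ell-\ell|/|\eps|$.
\end{enumerate}
In all three cases
\begin{equation}\label{e:plus}
(\tilde A-A)_+=o(\tilde\mu+\ell).
\end{equation}

We apply \eqref{e:gron} and \eqref{e:gron2} to $\tilde W$, for which $V=\tilde A-A-\tilde\mu\cos^{-2}\varphi+\Oh(1)$. On the real interval $|\varphi|\le(1+\xi)^{-1}$ we have $P\asymp P(0)$. So the normalization and the interior estimate give $P(0)\le C\ell(1+\xi)$. By \eqref{e:crude}, $2q+V/q>0$ on the vertical segment. Integrating \eqref{e:gron2} there, and \eqref{e:gron} on the second segment, we obtain
\begin{align*}
\log\frac{P(\varphi)}{P(0)}\le2\Phi_\ell(\varphi)+C
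&+\frac1\ell\Big(2\tau_1(\tilde A-A)_+-\frac{\tau_0-2}2(A-\tilde A)_+-\frac{\tilde\mu}3\Big)\\
&+\frac C\ell\big(|\tilde A-A|+e^{-2\tau_0}\tilde\mu\big).
\end{align*}
Fix $\tau_0$ large, depending only on $n$. By \eqref{e:plus}, the right side is eventually at most $2\Phi_\ell+C-c\xi$. Since $h_{\tilde m}/h_m\le C(1+\xi)^n$, comparison with \eqref{e:size} gives $|\tilde F|\le Ce^{-c\xi}|F_\ell|$. There are at most $C\ell^n$ states in cases (a) and (b), so
\[
\sum|\tilde F/F_\ell|\le C\ell^ne^{-c\ell^{1/3}}+C\sum_{k\ge1}e^{-ck/|\eps|}\to0 .\qedhere
\]
\end{proof}

The last lemma says that functions which grow like successive powers form a basis. It is related to the classical expansions of Pincherle type \cite{boas}, but only consecutive ratios are controlled.

\begin{lem}\label{l:basis}
Let $K,R_0\ge1$ and $R=64K^2R_0$. Let $e_0,e_1,\dots$ be holomorphic near the disc $|y|\le R$. Suppose that $1/2\le|e_0|\le2$ on the disc, and that $K^{-1}\le|e_{\ell+1}/(ye_\ell)|\le K$ for $R_0\le|y|\le R$. Then every $\Psi$ holomorphic near the disc has an expansion
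\[
\Psi=\sum_{\ell\ge0}c_\ell e_\ell,\qquad|c_\ell|\le3(8KR_0)^{-\ell}\sup_{|y|\le R}|\Psi| ,
\]
which converges uniformly on $|y|\le R_0$.
\end{lem}

\begin{proof}
Put $\|c\|=\sup_\ell(8KR_0)^\ell|c_\ell|$. On $|y|\le R_0$ the maximum principle gives $|c_\ell e_\ell|\le2\cdot8^{-\ell}\|c\|$. Define
\[
\mathcal M_k(\Psi)=\frac1{2\pi i}\oint\frac{\Psi}{e_k}\frac{dy}y ,
\]
where the contour is either boundary circle of the annulus. Then $\mathcal M_k(e_k)=1$. Using the inner circle, $|\mathcal M_k(e_\ell)|\le(KR_0)^{\ell-k}$ for $\ell>k$. Using the outer one, $|\mathcal M_k(e_\ell)|\le(K/R)^{k-\ell}$ for $\ell<k$, and $|\mathcal M_k(\Psi)|\le2(K/R)^k\sup|\Psi|$. So the matrix $\mathcal M_k(e_\ell)$ is within $2/7$ of the identity in the operator norm for $\|\cdot\|$. Hence every expansion of $\Psi$ with $\|c\|<\infty$ satisfies $\|c\|\le3\sup|\Psi|$.

The mean of $\log|e_{\ell+1}/(ye_\ell)|$ over a circle in the annulus is an affine function of $\log|y|$ with integer slope. As $R/R_0>K^2$, the slope is zero. So $e_\ell$ has exactly $\ell$ zeros in the disc.

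Suppose first that $e_\ell=y^{\ell-N}e_N$ for all $\ell\ge N$. The holomorphic multiples of $e_N$ have expansions with $\|c\|<\infty$ by Taylor's theorem, and they form a subspace of codimension $N$. By the bound just proved, applied to $\Psi=0$, the functions $e_0,\dots,e_{N-1}$ are independent modulo this subspace. So every $\Psi$ has an expansion.

In general, replace $e_\ell$ by $y^{\ell-N}e_N$ for $\ell\ge N$. This preserves the hypotheses. Then let $N\to\infty$ along a subsequence for which each coefficient converges, and use dominated convergence.
\end{proof}

We can now prove the proposition. Let $e_0=1+\eps y$. Since $F_1$ tends to a positive multiple of $1-y$, we may enlarge $K$ so that Lemma~\ref{l:growth}(1) also holds for $F_1/(ye_0)$. Fix $R=64(3K)^2R_0$.

By \eqref{e:GF} and Lemma~\ref{l:growth}(2), there is $\ell_0\ge2$ such that for $\ell\ge\ell_0$ and small $\eps$ we have $\sum\tilde\varkappa|\tilde F|\le\frac12\varkappa|F_\ell|$ on the annulus. At most $C\ell^n$ eigenvalues lie within $|\eps|/10$ of the selected one. So on each side of it this window contains an interval of length $c|\eps|\ell^{-n}$ free of eigenvalues. Let $I_\ell$ be the cluster between these two intervals. For $\ell<\ell_0$, let $I_\ell$ be the selected state alone, as \eqref{e:bounded} permits. In particular $I_1$ is the state $(1,0,1)$, which has the properties stated in the proposition.

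Put $e_\ell=(1+\eps y)G_{I_\ell}/\varkappa$, where $\varkappa\ge c$ belongs to the $\ell$th selected state. This is an entire function of $y$, and $|e_\ell-F_\ell|\le\frac12|F_\ell|$ on the annulus. So Lemma~\ref{l:basis} applies, with $3K$ in place of $K$.

The ground state of $E$ has labels $(0,0,1)$. Since $y$ is a constant plus a spherical harmonic of degree two, the first order term in $\eps\lambda$ of its angular factor is affine in $y$. Thus, uniformly on $|y|\le R$, the function $(1+\eps y)G_0$ is a bounded constant, plus an affine function of size $\Oh(\eps)$, plus $\Oh(\eps^2)$. As $e_1=c(1-y)+\Oh(\eps)$, we can write
\[
(1+\eps y)G_0=\alpha_0e_0+\alpha_1e_1+\Psi,\qquad|\alpha_1|\le C|\eps|,\qquad\sup_{|y|\le R}|\Psi|\le C\eps^2 .
\]
Expanding $\Psi$ by Lemma~\ref{l:basis}, restricting to $0\le y\le1$, and dividing by $1+\eps y$ gives \eqref{e:exp}. \qed

\end{document}
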